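\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \eps {\varepsilon}
\def \Id {{\rm Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Universal bounds for the spectrum of optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\nabla \Phi$ be the Brenier map between two arbitrary log-concave probability measures on $\RR^n$.
Klartag and Kolesnikov proved that the eigenvalues of $D^2 \Phi$ are concentrated on a logarithmic scale.
We determine where they concentrate. Up to factors that are on average bounded by a universal constant,
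they are the eigenvalues of the linear Brenier map between two Gaussians with the same covariances.
We obtain sharp, dimension-free moment bounds for the deviation from the Gaussian case.
\end{abstract}

\section{Introduction}
\label{sec_intro}

Suppose that $\mu$ and $\nu$ are probability measures on $\RR^n$ with invertible covariance matrices
$\Sigma_\mu$ and $\Sigma_\nu$, and that $\mu$ has a density. By the theorem of Brenier \cite{brenier} and McCann \cite{mccann},
some convex function $\Phi$ satisfies $(\nabla \Phi)_* \mu = \nu$, and its gradient, the Brenier map, is unique up to a $\mu$-null set.
We write $D^2 \Phi$ for the Hessian in the sense of Alexandrov, which exists $\mu$-almost everywhere. No smoothness is assumed.
When both measures are Gaussian, $D^2 \Phi$ is the constant matrix
$$ A = \Sigma_\mu^{-1/2} \left( \Sigma_\mu^{1/2} \Sigma_\nu \Sigma_\mu^{1/2} \right)^{1/2} \Sigma_\mu^{-1/2}, $$
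the only positive-definite solution of $A \Sigma_\mu A = \Sigma_\nu$. We define $A$ by this formula for all $\mu$ and $\nu$.

\medskip
A measure is called log-concave here if it has a density $e^{-V}$ with $V: \RR^n \rightarrow \RR \cup \{ +\infty \}$ convex.
It is isotropic if it is centered and its covariance matrix is the identity. Let $\lambda_1(x) \leq \ldots \leq \lambda_n(x)$
be the eigenvalues of $D^2 \Phi(x)$, and let $X$ have law $\mu$. Klartag and Kolesnikov \cite{KK} showed that if $\mu$ and $\nu$ are log-concave
and $\Phi$ is $C^2$-smooth, then
\begin{equation}
Var \left[ \log \lambda_i(X) \right] \leq 4 \qquad \qquad (i=1,\ldots,n). \label{eq_KK}
\end{equation}
Thus each eigenvalue has a typical order of magnitude, but (\ref{eq_KK}) does not say what it is.
Our first result is that these orders of magnitude are governed by the two covariance matrices alone.
The letters $c, C$ denote positive universal constants, which may change from line to line.

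\begin{theorem}
Let $\mu$ and $\nu$ be log-concave probability measures on $\RR^n$, let $\nabla \Phi$ be the Brenier map between them, and let $X$ have law $\mu$.
Write $\alpha_1 \leq \ldots \leq \alpha_n$ for the eigenvalues of $A$. Then
$$ \frac{1}{n} \sum_{i=1}^n \EE \log^2 \frac{\lambda_i(X)}{\alpha_i} \leq C. $$
\label{thm1}
\end{theorem}

Theorem \ref{thm1} is a consequence of a comparison between the matrices themselves. Denote by
$$ \sigma_1(x) \leq \ldots \leq \sigma_n(x) $$
the eigenvalues of $A^{-1/2} D^2 \Phi(x) A^{-1/2}$. If both measures are isotropic then $A = \Id$ and $\sigma_i = \lambda_i$.

\begin{theorem} In the setting of Theorem \ref{thm1}, for any $-1 < p < 1$,
$$ \frac{1}{n} \sum_{i=1}^n \EE \, \sigma_i(X)^p \leq \frac{C}{1 - |p|}. $$
\label{thm2}
\end{theorem}

\begin{remark}{\rm Theorem \ref{thm2} is optimal, up to the value of $C$, in each dimension and for each $p$.
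Take $\mu$ uniform on the cube $[0, \sqrt{12}]^n$, and let $\nu$ be the product of $n$ standard exponential laws. Then $A = \Id$,
and $D^2 \Phi(X)$ is diagonal with entries $1 / (\sqrt{12} U_i)$, where the $U_i$ are independent and uniform in $[0,1]$.
The left-hand side equals $12^{-p/2} / (1-p)$ for $p < 1$, and it is infinite for $p = 1$. For negative $p$, exchange $\mu$ and $\nu$.
} \label{rem_sharp}
\end{remark}

If $\mu$ is the standard Gaussian and $\nu$ is isotropic, then $\sum_i \EE \log \lambda_i(X)$ is the difference between the entropies of $\nu$ and $\mu$.
The statement that this difference is at least $-Cn$ is an equivalent form \cite{BM1} of Bourgain's slicing conjecture, which was proved by Klartag and Lehec \cite{KL} using a bound of Guan \cite{guan}.
The slicing theorem is therefore an estimate for the determinant of $D^2 \Phi$, and Theorem \ref{thm2} extends it to the entire spectrum.

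\medskip We can also bound the eigenvalues one at a time.

\begin{theorem} In the setting of Theorem \ref{thm1}, put $R_k = C (n/k) \log (2n/k)$ for $k=1,\ldots,n$. Then for any $r > 0$,
$$ \PP \left( \sigma_{n+1-k}(X) \geq e^r R_k \right) \leq 2 e^{-c r \sqrt{k}}
\qquad \text{and} \qquad \PP \left( \sigma_{k}(X) \leq \frac{e^{-r}}{R_k} \right) \leq 2 e^{-c r \sqrt{k}}. $$
Moreover, with probability at least $1 - 4 e^{-c \sqrt{k}}$,
\begin{equation}
\frac{\alpha_{i-k+1}}{e R_k} \leq \lambda_i(X) \leq e R_k \, \alpha_{i+k-1} \qquad \qquad (k \leq i \leq n+1-k). \label{eq_interlace}
\end{equation}
\label{thm3}
\end{theorem}

In the example of Remark \ref{rem_sharp} the $k$-th largest eigenvalue has order $n/k$, so that at most the logarithm in $R_k$ could be saved.
Here is a geometric reading of Theorem \ref{thm3}. Take any two convex bodies whose uniform measures are isotropic, and let $0 < \eps < 1/2$.
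Outside a set of relative volume $4e^{-c \sqrt{\eps n}}$, the differential of the Brenier map between them changes lengths by a factor of at most
$C \eps^{-1} \log(1/\eps)$, up or down, on a subspace of dimension at least $(1 - 2\eps) n$.

\medskip Once the spectrum is confined in this way, most eigenvalues have very little room to fluctuate.
In the isotropic case the following corollary replaces the constant in (\ref{eq_KK}) by $o(1)$, for all but $o(n)$ of the indices.

\begin{corollary} In the setting of Theorem \ref{thm1},
$$ \frac{1}{n} \sum_{i=1}^n \sqrt{ Var \left[ \log \sigma_i(X) \right] } \leq C \left( \frac{\log (2n)}{n} \right)^{1/3}. $$
\label{cor_rigid}
\end{corollary}

An upper bound survives even when nothing is assumed about the target measure. The critical exponent then drops from $1$ to $2/3$.

\begin{theorem} Let $\mu$ be log-concave, and let $\nu$ be any probability measure on $\RR^n$ with an invertible covariance matrix. Then for $0 < p < 2/3$,
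$$ \frac{1}{n} \sum_{i=1}^n \EE \, \sigma_i(X)^p \leq C_p, $$
where $C_p$ depends only on $p$. For $p = 2/3$ the left-hand side may be infinite.
\label{thm4}
\end{theorem}

It is tempting to strengthen Theorem \ref{thm2} to a matrix inequality, with a bound in each direction and not only for the trace. This is impossible.

\begin{proposition} For each $n \geq 2$ there exist an isotropic, log-concave measure $\mu$ on $\RR^n$ and a unit vector $v$, such that
the Brenier map from $\mu$ to the standard Gaussian measure satisfies
$$ \EE \left[ \left( D^2 \Phi(X) \right)^p v \cdot v \right] \geq c \, n^{p/2} \qquad \qquad (0 < p < 1). $$
\label{prop_example}
\end{proposition}

Upper bounds for $D^2 \Phi$ go back to Caffarelli's contraction theorem \cite{caf}. Later estimates include those of Kolesnikov \cite{kol},
Colombo and Fathi \cite{CF} and Gw\'o\'zd\'z \cite{gwozdz}. In the recent work on slicing and on the Kannan-Lov\'asz-Simonovits conjecture,
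Hessian bounds for the moment map were obtained by Chen and Klartag \cite{CK} and E. Milman \cite{milman}, and transportation of the Gaussian measure was used by Kipp and Milman \cite{KM}.
In all of these results at least one of the two measures is special: it is Gaussian, or its potential obeys a quantitative bound, or it is tied to the other measure by the moment map equation.
For a general log-concave pair, we know of no earlier dimension-free information on the location of the spectrum, apart from the determinant.

\medskip
The results above all rest on Theorem \ref{thm_main} below, a sharp bound on the entropy of $X + \delta Y$ for two isotropic, log-concave random vectors
that may be dependent in any manner. When $Y = \nabla \Phi(X)$, the entropy gained is $\EE \log \det (\Id + \delta D^2 \Phi(X))$, which detects the eigenvalues
larger than $1/\delta$. The Monge-Amp\`ere equation is never differentiated in this argument, and so the boundaries of the supports cause no difficulty.
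The deep external ingredient is the third moment bound (\ref{eq_third}) of Bizeul \cite{bizeul} and Letwin \cite{letwin}. This bound already implies the slicing theorem,
and we claim no independent proof of the latter. The concentration inequality of \cite{KK} enters in Theorem \ref{thm3} and Corollary \ref{cor_rigid}.

\medskip Section \ref{sec_cov} estimates the covariance matrix along a stochastic localization process. Section \ref{sec_convex} uses this to compare convex functionals
of two log-concave measures, and Section \ref{sec_entropy} contains the entropy bound. In Section \ref{sec_smooth} we remove the smoothness assumption from the concentration inequality of \cite{KK}.
The statements of this introduction are derived in Section \ref{sec_cor}. Throughout, $G$ is a standard Gaussian random vector, independent of everything else unless stated otherwise.
Inequalities between symmetric matrices are in the sense of quadratic forms, $M_+$ is the positive part of a symmetric matrix $M$, and $M_n^+(\RR)$ is the set of positive-definite $n \times n$ matrices.

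\section{The covariance process}
\label{sec_cov}

We shall use the following fact. If $Z$ is an isotropic, log-concave random vector in $\RR^n$, then
\begin{equation}
\sum_{j,k=1}^n \left( \EE \left[ (Z \cdot u) Z_j Z_k \right] \right)^2 \leq 8 |u|^2 \qquad \qquad (u \in \RR^n). \label{eq_third}
\end{equation}
It was obtained by Bizeul \cite{bizeul} and Letwin \cite{letwin}, who adapted the method of Chen and Klartag \cite{CK}.
It is stated in this form in the introduction of \cite{BKL}.

\medskip
In this section $\mu$ is isotropic, log-concave and compactly supported. We run Eldan's stochastic localization \cite{eldan}, in the controlled form
described by Lee and Vempala \cite{LV}. Let $\mu_t$ be the probability measure whose density with respect to $\mu$ is proportional to
$\exp(\theta_t \cdot x - B_t x \cdot x / 2)$. Write $a_t$ for its barycenter and $\Gamma_t$ for its covariance matrix. The parameters solve
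$$ d \theta_t = Q_t^{1/2} dW_t + Q_t a_t \, dt, \qquad dB_t = Q_t \, dt, \qquad Q_t = (\Id + \Gamma_t)^{-1}, $$
with $\theta_0 = 0$ and $B_0 = 0$, where $W_t$ is a standard Brownian motion. The coefficients are bounded, smooth functions of $(\theta, B)$, so the solution exists for all times.
Each $\mu_t$ is log-concave, and $\Gamma_t$ is positive-definite. By It\^o's formula, the density $p_t$ of $\mu_t$ satisfies $dp_t(x) = p_t(x) (x - a_t) \cdot Q_t^{1/2} dW_t$. Hence $\EE \mu_t = \mu$, and
\begin{equation}
d a_t = \Gamma_t Q_t^{1/2} dW_t, \qquad d \Gamma_t = \int (x - a_t)^{\otimes 2} \, (x - a_t) \cdot Q_t^{1/2} dW_t \, d \mu_t(x) - \Gamma_t Q_t \Gamma_t \, dt. \label{eq_sde}
\end{equation}
The control $Q_t$ slows the process down in directions of large variance. As a result, the estimate for each power of $\Gamma_t$ closes on itself.

\begin{lemma} For any integer $m \neq 0$ and any $t \geq 0$ we have $\EE \, Tr (\Gamma_t^m) \leq n e^{9 m^2 t}$. \label{lem_powers}
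\end{lemma}

\begin{proof} We compute the drift of $Tr(\Gamma_t^m)$ at a given time, using an orthonormal basis in which $\Gamma_t$ is diagonal with entries $\gamma_1,\ldots,\gamma_n$.
Let $\xi_{ijk}$ be the third moments of the isotropic image of $\mu_t$ under $x \mapsto \Gamma_t^{-1/2}(x - a_t)$. According to (\ref{eq_third}), $\sum_{j,k} \xi_{ijk}^2 \leq 8$ for every $i$.
By (\ref{eq_sde}), the $(i,j)$-entry of $\Gamma_t$ has quadratic variation at rate
$$ \gamma_i \gamma_j \sum_{k=1}^n \frac{\gamma_k}{1 + \gamma_k} \xi_{ijk}^2 \leq \gamma_i \gamma_j \sum_{k=1}^n \xi_{ijk}^2. $$
The second derivative of $\Gamma \mapsto Tr(\Gamma^m)$ in a symmetric direction $M$ equals $\sum_{i,j} d_{ij} M_{ij}^2$, where $d_{ij} \geq 0$ is the divided difference of $x \mapsto m x^{m-1}$
at the points $\gamma_i, \gamma_j$. Explicitly, for $q \geq 1$,
$$ \gamma_i \gamma_j d_{ij} = q \sum_{\ell=1}^{q-1} \gamma_i^{\ell} \gamma_j^{q - \ell} \quad \text{if } m = q, \qquad \qquad
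\gamma_i \gamma_j d_{ij} = q \sum_{\ell=0}^{q} \gamma_i^{-\ell} \gamma_j^{-(q - \ell)} \quad \text{if } m = -q. $$
Pairing $\ell$ with $q - \ell$, we see that $\gamma_i \gamma_j d_{ij} \leq m(m-1) (\gamma_i^m + \gamma_j^m)/2$ in both cases. The drift of $Tr(\Gamma_t^m)$ is thus at most
$$ \frac{m(m-1)}{2} \sum_{i,j,k} \gamma_i^m \xi_{ijk}^2 - m \sum_i \frac{\gamma_i^{m+1}}{1 + \gamma_i} \leq \left( 4m(m-1) + |m| \right) Tr(\Gamma_t^m) \leq 9 m^2 \, Tr(\Gamma_t^m). $$
Therefore $e^{-9m^2 t} Tr(\Gamma_t^m)$ is a non-negative local supermartingale starting at $n$, and Fatou's lemma completes the proof.
\end{proof}

\begin{corollary} Put $b = e^3$. For any integer $q \geq 1$ and any $0 \leq s \leq 1/(9q)$,
$$ \EE \, Tr \left[ (\Gamma_s - b \, \Id)_+ \right] \leq b n e^{-2q}, $$
and the expected number of eigenvalues of $\Gamma_s$ below $1/b$ is at most $n e^{-2q}$.
\label{cor_tails}
\end{corollary}

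\begin{proof} For $\gamma > 0$ we have $(\gamma - b)_+ \leq b (\gamma / b)^q$ and $1_{\{\gamma < 1/b\}} \leq (b \gamma)^{-q}$.
Apply Lemma \ref{lem_powers} with $m = \pm q$, noting that $9 q^2 s \leq q$.
\end{proof}

\section{Comparing convex functionals}
\label{sec_convex}

Let $\mathcal C$ be the class of smooth functions $f: \RR^n \rightarrow \RR$ with $0 \leq D^2 f \leq \Id$. It is closed under averaging of translates and under the rescaling $f \mapsto K^{-2} f(K \, \cdot)$.
If $f \in \mathcal C$ and $Z$ is centered, then $K \mapsto \EE f(KZ)$ is non-decreasing on $[0, \infty)$.

\medskip
The idea of comparing log-concave and Gaussian vectors by stochastic localization is due to Eldan and Lehec \cite{EL} for upper bounds, and to Bizeul and Klartag \cite{BK} for lower bounds.
See also \cite{bizeul, reverse}. The comparison of norms in \cite{EL, BK, bizeul} loses powers of $\log n$. The version that we need has a free parameter in place of $\log n$,
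and an error that is exponentially small in this parameter.

\begin{lemma} Let $X$ be isotropic and log-concave in $\RR^n$. Then for any $f \in \mathcal C$ and any integer $q \geq 1$,
\begin{enumerate}
\item[(i)] $\displaystyle \EE f \left( c \, G / \sqrt{q} \right) \leq \EE f(X) + n e^{-2q}$.
\item[(ii)] $\displaystyle \EE f(X) \leq \EE f \left( C \sqrt{q} \, G \right) + C q n e^{-2q}$.
\end{enumerate}
\label{lem_gauss}
\end{lemma}

\begin{proof} The function $f$ grows at most quadratically. By conditioning $X$ on large balls and restoring isotropy, we may assume that its law $\mu$ is compactly supported.
We use the process of Section \ref{sec_cov} up to time $t = 1/(9q)$. The martingale $a_s$ is bounded and starts at the origin, and its covariation rate is
$$ S_s = \Gamma_s^2 (\Id + \Gamma_s)^{-1} \leq \Gamma_s. $$
For $g \in \mathcal C$ and $\beta > 0$ set $u(s,x) = \EE g(x + \sqrt{\beta(t-s)} \, G)$. It\^o's formula gives
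$$ \EE g(a_t) - \EE g(\sqrt{\beta t} \, G) = \frac{1}{2} \int_0^t \EE \, Tr \left[ D^2 u(s, a_s) (S_s - \beta \Id) \right] ds. $$
Since $0 \leq D^2 u \leq \Id$, it follows that
\begin{equation}
-\frac{1}{2} \int_0^t \EE \, Tr \left[ (\beta \Id - S_s)_+ \right] ds \leq \EE g(a_t) - \EE g(\sqrt{\beta t} \, G) \leq \frac{1}{2} \int_0^t \EE \, Tr \left[ (S_s - \beta \Id)_+ \right] ds. \label{eq_ito}
\end{equation}

To prove (i), take $g = f$ and $\beta = 1/(2b^2)$. An eigenvalue of $S_s$ is smaller than $\beta$ only if the corresponding eigenvalue of $\Gamma_s$ is smaller than $1/b$.
By Corollary \ref{cor_tails}, the left-hand side of (\ref{eq_ito}) is at least $-n e^{-2q}$. Jensen's inequality gives $\EE f(a_t) \leq \EE \int f d \mu_t = \EE f(X)$, and (i) follows.

\medskip For (ii) we use Harg\'e's inequality \cite{harge}: if a probability measure with barycenter $a$ has a log-concave density with respect to a Gaussian measure of covariance $\Sigma$,
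then the integral of any convex function $f$ against it is at most $\EE f(a + \Sigma^{1/2} G)$. This applies to $\mu_t$ with $\Sigma = B_t^{-1}$. The matrix inverse is operator convex, and therefore
$$ B_t^{-1} \leq \frac{1}{t^2} \int_0^t (\Id + \Gamma_s) ds \leq \frac{1+b}{t} \Id + E, \qquad \text{where} \qquad E = \frac{1}{t^2} \int_0^t (\Gamma_s - b \, \Id)_+ ds. $$
Adding an independent centered Gaussian vector of covariance $E$ cannot decrease the expectation of $f \in \mathcal C$, and it increases it by at most $Tr(E)/2$. Consequently, with $g(x) = \EE f(x + \sqrt{(1+b)/t} \, G)$,
$$ \EE f(X) = \EE \int f d \mu_t \leq \EE g(a_t) + \frac{1}{2} \EE \, Tr(E) \leq \EE g(a_t) + \frac{b}{2t} n e^{-2q}. $$
The right-hand inequality in (\ref{eq_ito}) with $\beta = b$, together with Corollary \ref{cor_tails}, yields
$$ \EE g(a_t) \leq \EE f \left( \sqrt{bt + (1+b)/t} \; G \right) + \frac{bt}{2} n e^{-2q}. $$
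Since $t = 1/(9q)$, we obtain (ii).
\end{proof}

\begin{proposition} Let $X$ and $Y$ be isotropic and log-concave in $\RR^n$. Then for any $f \in \mathcal C$ and $r \geq 1$,
$$ \EE f(Y) \leq \EE f(C_0 r X) + n e^{-r}, $$
where $C_0 \geq 1$ is a universal constant. \label{prop_dom}
\end{proposition}

\begin{proof} Apply Lemma \ref{lem_gauss}(ii) to $Y$ and $f$. Then apply Lemma \ref{lem_gauss}(i) to $X$ and $K^{-2} f(K \, \cdot)$, where $K = Cq / c$. This gives
$$ \EE f(Y) \leq \EE f(K X) + (Cq + K^2) n e^{-2q} \leq \EE f(KX) + C' n e^{-q} $$
for a universal constant $C' \geq 1$. Choose $q = \lceil r + \log C' \rceil$.
\end{proof}

\section{Entropy of a dependent sum}
\label{sec_entropy}

The entropy of a random vector $Z$ with a finite second moment and density $\rho$ is $h(Z) = -\int \rho \log \rho$. We put $h(Z) = -\infty$ if $Z$ has no density.
Recall that adding an independent random vector does not decrease the entropy, and that
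\begin{equation}
h(Z) \leq \EE \, U(Z) \qquad \qquad \text{whenever} \quad \int_{\RR^n} e^{-U} = 1. \label{eq_gibbs}
\end{equation}
Reverse entropy power inequalities, such as that of Bobkov and Madiman \cite{BM2}, bound the entropy of a sum with an additive error $Cn$. Here the error per coordinate tends to zero with the size of the perturbation,
and independence is not required.

\begin{theorem} Let $X$ be an isotropic, log-concave random vector in $\RR^n$, let $Y$ be a random vector in $\RR^n$ defined on the same probability space, and let $0 < \delta \leq 1/4$.
\begin{enumerate}
\item[(i)] If $Y$ is isotropic and log-concave, then $\displaystyle h(X + \delta Y) \leq h(X) + C n \delta \log (1/\delta)$.
\item[(ii)] If $\EE |Y|^2 \leq n$, then $\displaystyle h(X + \delta Y) \leq h(X) + C n \delta^{2/3} \log (1/\delta)$.
\end{enumerate}
\label{thm_main}
\end{theorem}

Part (i) cannot be improved, as may be seen from Remark \ref{rem_sharp} and formula (\ref{eq_logdet}) below.
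For $\eps > 0$ write $X_\eps = X + \eps G$, and let $e^{-V_\eps}$ be its density. The function $V_\eps$ is smooth, and it is convex by Pr\'ekopa's theorem.
Its Hessian equals $\eps^{-2} \Id - \eps^{-4} Cov(X | X_\eps = \cdot \,)$, so that
\begin{equation}
0 \leq D^2 V_\eps \leq \eps^{-2} \Id. \label{eq_semi}
\end{equation}
The next lemma combines Proposition \ref{prop_dom} with an argument of Cover and Zhang \cite{CZ}, who treated two identically distributed summands.

\begin{lemma} Let $0 < \eps \leq 1/2$ and $\delta > 0$. Let $Y$ be isotropic and log-concave, with an arbitrary dependence on $X$ and on $G$. Then
$$ h(X_\eps + \delta Y) \leq h(X_\eps) + C n \delta \log(1/\eps). $$
\label{lem_step}
\end{lemma}

\begin{proof} Set $r = 2 \log(1/\eps) \geq 1$ and $K = C_0 r$. By (\ref{eq_semi}), the function $f(x) = \eps^2 K^2 V_\eps(x/K)$ belongs to $\mathcal C$. Proposition \ref{prop_dom} and Jensen's inequality give
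\begin{equation}
\EE V_\eps(Y/K) \leq \EE V_\eps(X) + \frac{n e^{-r}}{\eps^2 K^2} \leq \EE V_\eps(X_\eps) + n = h(X_\eps) + n. \label{eq_cross}
\end{equation}
Let $\eta = K \delta$. Then
$$ \frac{X_\eps + \delta Y}{1 + \eta} = \frac{1}{1 + \eta} X_\eps + \frac{\eta}{1 + \eta} \cdot \frac{Y}{K}. $$
We apply (\ref{eq_gibbs}) with $U(z) = V_\eps(z / (1+\eta)) + n \log(1 + \eta)$. From the convexity of $V_\eps$ and (\ref{eq_cross}),
$$ h(X_\eps + \delta Y) \leq \frac{h(X_\eps)}{1 + \eta} + \frac{\eta}{1 + \eta} \left( h(X_\eps) + n \right) + n \log(1 + \eta) \leq h(X_\eps) + 2 n \eta, $$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Taking $Y = G$ and $\delta = \eps$ in Lemma \ref{lem_step}, we get
$$ h(X_{2 \eps}) - h(X_\eps) \leq C n \eps \log(1/\eps) \qquad \qquad (0 < \eps \leq 1/2). $$
Moreover, $\limsup_{\eps \rightarrow 0} h(X_\eps) \leq h(X)$. Indeed, the second moments converge, and the relative entropy with respect to the Gaussian measure is weakly lower semi-continuous.
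Summing over dyadic scales,
\begin{equation}
h(X_\eps) - h(X) \leq C n \sum_{j=1}^{\infty} \frac{\eps}{2^j} \log \frac{2^j}{\eps} \leq C n \eps \log(1/\eps) \qquad \qquad (0 < \eps \leq 1/2). \label{eq_noise}
\end{equation}
From now on $G$ is independent of $(X,Y)$, and hence $h(X + \delta Y) \leq h(X_\eps + \delta Y)$ for every $\eps > 0$. Part (i) follows from Lemma \ref{lem_step} and (\ref{eq_noise}) with $\eps = \delta$.

\medskip For (ii), consider the Fisher information $J(\eps) = \EE |\nabla V_\eps(X_\eps)|^2$. It is non-increasing in $\eps$, and de Bruijn's identity states that the derivative of $h(X_\eps)$ with respect to $\eps^2$ is $J(\eps)/2$.
Thus by (\ref{eq_noise}),
$$ J(\eps) \leq \frac{2 \left( h(X_\eps) - h(X) \right)}{\eps^2} \leq \frac{C n \log(1/\eps)}{\eps}. $$
In the spirit of Polyanskiy and Wu \cite{PW}, we use (\ref{eq_gibbs}) with $U = V_\eps$, followed by (\ref{eq_semi}) and the Cauchy-Schwarz inequality:
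$$ h(X_\eps + \delta Y) \leq \EE V_\eps(X_\eps + \delta Y) \leq h(X_\eps) + \delta \sqrt{n J(\eps)} + \frac{n \delta^2}{2 \eps^2}. $$
The choice $\eps = \delta^{2/3} \leq 1/2$ and another application of (\ref{eq_noise}) prove (ii).
\end{proof}

\section{Concentration without smoothness}
\label{sec_smooth}

We equip $M_n^+(\RR)$ with the metric $dist(M, N) = \| \log (M^{-1/2} N M^{-1/2}) \|_{HS}$. The map $M \mapsto A^{-1/2} M A^{-1/2}$ is an isometry.
By \cite[Lemma 2.4]{KK}, the map sending $M$ to the ordered vector of the logarithms of its eigenvalues is $1$-Lipschitz into the Euclidean space $\RR^n$.

\medskip We also need the Jacobian equation of McCann \cite[Theorem 4.4]{mccann2}. If the gradient of a convex function $\Psi$ pushes a probability density $\rho_0$ forward to a probability density $\rho_1$, then
\begin{equation}
\rho_0(x) = \rho_1(\nabla \Psi(x)) \det D^2 \Psi(x) \qquad \qquad \text{for } \rho_0\text{-almost every } x. \label{eq_jac}
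\end{equation}
In particular $D^2 \Psi(x) \in M_n^+(\RR)$ at these points, and the Hessian of the Legendre transform $\Psi^*$ at $\nabla \Psi(x)$ is its inverse.

\begin{proposition} In the setting of Theorem \ref{thm1}, let $F: M_n^+(\RR) \rightarrow \RR$ be $1$-Lipschitz and put $\xi = F(D^2 \Phi(X))$. Then $\xi$ is integrable, and
$$ Var[\xi] \leq 4, \qquad \qquad \EE \exp \left( c |\xi - \EE \xi| \right) \leq 2. $$
\label{prop_conc}
\end{proposition}

\begin{proof} When $\Phi$ is $C^2$-smooth in the interior of the support of $\mu$, the law of $D^2 \Phi(X)$ satisfies a Poincar\'e inequality with constant $4$ by \cite[Theorem 5.1]{KK},
and the proposition follows from the theorem of Gromov and Milman \cite{GM}. As recalled in \cite[Section 1]{KK}, Caffarelli's regularity theory supplies this smoothness if both measures have full support.

\medskip In general, let $\mu_N$ and $\nu_N$ be the convolutions of $\mu$ and $\nu$ with the centered Gaussian of covariance $\Id / N$, and let $\nabla \Phi_N$ be the Brenier map between them.
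Abbreviate $H = D^2 \Phi$ and $H_N = D^2 \Phi_N$. We will show that along a subsequence,
\begin{equation}
H_N \longrightarrow H \qquad \text{in } \mu\text{-measure.} \label{eq_measure}
\end{equation}
This suffices. Indeed, $\mu_N \rightarrow \mu$ in total variation, so the law of $F(H_N)$ under $\mu_N$ converges weakly to the law of $\xi$.
The uniform exponential bound forces the expectations to converge, and both inequalities pass to the limit by Fatou's lemma.

\medskip Let $\Omega$ be the interior of the support of $\mu$. The densities of $\mu_N$ and $\nu_N$ converge locally uniformly in the interiors of the supports of $\mu$ and $\nu$, respectively.
The integrals $\int |\nabla \Phi_N|^2 d \mu_N = \int |y|^2 d \nu_N$ are bounded. By convexity, after adding constants and passing to a subsequence, $\Phi_N$ converges locally uniformly in $\Omega$ to a convex function,
and the gradients converge almost everywhere. The limiting gradient pushes $\mu$ forward to $\nu$, so it equals $\nabla \Phi$. We draw two conclusions.
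First, the matrix-valued measures $H_N dx$ converge weakly in $\Omega$ to the distributional Hessian of $\Phi$, whose absolutely-continuous part is $H dx$.
Second, $\det H_N \rightarrow \det H$ almost everywhere in $\Omega$, by (\ref{eq_jac}).

\medskip By the theorems of Lusin and Egorov, there are compact sets $K \subset \Omega$ with $\mu(K)$ arbitrarily close to one and with the following properties:
the singular part of the Hessian gives no mass to $K$, the restriction of $H$ to $K$ is continuous and positive-definite, and $\log \det H_N \rightarrow \log \det H$ uniformly on $K$.
Extend $H^{-1}|_K$ to a continuous, positive-definite field $M$ on a neighborhood of $K$. We test the weak convergence against $\chi M$, where $\chi$ is a continuous cutoff function with $\chi \geq 1_K$,
and then let $\chi$ decrease to $1_K$. Since $Tr(M H_N) \geq 0$, this gives
$$ \limsup_{N \rightarrow \infty} \int_K Tr(H^{-1} H_N) \, dx \leq \int_K Tr(H^{-1} H) \, dx = n \, Vol_n(K). $$
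Therefore
$$ \limsup_{N \rightarrow \infty} \int_K \left[ Tr(H^{-1} H_N) - n - \log \det (H^{-1} H_N) \right] dx \leq 0. $$
The integrand is the sum of the non-negative numbers $s - 1 - \log s$, where $s$ runs over the eigenvalues of $H^{-1/2} H_N H^{-1/2}$. All of these eigenvalues thus tend to one in measure on $K$, and (\ref{eq_measure}) is proven.
\end{proof}

\section{Consequences of Theorem \ref{thm_main}}
\label{sec_cor}

In this section $\sigma_i$ and $\lambda_i$ are evaluated at $X$. The link between entropy and the spectrum is the identity
\begin{equation}
\EE \sum_{i=1}^n \log (1 + \delta \sigma_i) = h \left( AX + \delta \nabla \Phi(X) \right) - h(AX) \qquad \qquad (\delta > 0). \label{eq_logdet}
\end{equation}
To verify it, note that $x \mapsto Ax + \delta \nabla \Phi(x)$ is the gradient of a uniformly convex function. Its inverse is Lipschitz, so the image of $\mu$ has a density.
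By (\ref{eq_jac}), the entropy of this image is $h(X) + \EE \log \det (A + \delta D^2 \Phi(X))$. Subtracting $h(AX) = h(X) + \log \det A$ gives (\ref{eq_logdet}).

\begin{proof}[Proof of Theorem \ref{thm2}]
By the definition of $A$, the log-concave random vectors $AX$ and $\nabla \Phi(X)$ have the same covariance matrix $\Sigma_\nu$. We center both and multiply them by $\Sigma_\nu^{-1/2}$.
This makes them isotropic, and it does not change the right-hand side of (\ref{eq_logdet}). Theorem \ref{thm_main}(i) with $\delta = 1/t$ now yields
\begin{equation}
\EE \sum_{i=1}^n \log \left( 1 + \frac{\sigma_i}{t} \right) \leq C n \frac{\log t}{t} \qquad \qquad (t \geq 4). \label{eq_key}
\end{equation}
Exchanging $\mu$ and $\nu$ replaces $\Phi$ by $\Phi^*$ and $A$ by $A^{-1}$. Hence (\ref{eq_key}) holds also with $1/\sigma_i$ in place of $\sigma_i$, and it is enough to consider $0 < p < 1$.
Since $\min \{ u, 1 \} \leq 2 \log(1+u)$ for $u \geq 0$, we have $\EE \sum_i \min \{ \sigma_i, t \} \leq C n \log t$ for $t \geq 4$. We integrate this by means of the formula
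\begin{equation}
\sigma^p = p(1-p) \int_0^{\infty} \min \{ \sigma, t \} \, t^{p-2} dt, \label{eq_power}
\end{equation}
using the trivial bound $\min \{ \sigma, t \} \leq t$ when $t < 4$. The result is
$$ \frac{1}{n} \sum_{i=1}^n \EE \sigma_i^p \leq 4^p + C (1-p) \int_1^{\infty} t^{p-2} \log t \, dt \leq 4 + \frac{C}{1-p}, $$
which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By the Lipschitz property recalled in Section \ref{sec_smooth},
$$ \sum_{i=1}^n \log^2 \frac{\lambda_i}{\alpha_i} \leq dist^2 \left( A, D^2 \Phi(X) \right) = \sum_{i=1}^n \log^2 \sigma_i \leq C \sum_{i=1}^n \left( \sigma_i^{1/2} + \sigma_i^{-1/2} \right). $$
It remains to use Theorem \ref{thm2} with $p = \pm 1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $L_j$ be the average of the $k$ numbers $\log \sigma_j, \ldots, \log \sigma_{j+k-1}$, for $1 \leq j \leq n+1-k$. It is a $k^{-1/2}$-Lipschitz function of $D^2 \Phi(X)$. By Proposition \ref{prop_conc},
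\begin{equation}
Var[L_j] \leq 4/k, \qquad \qquad \PP \left( |L_j - \EE L_j| \geq r \right) \leq 2 e^{-c r \sqrt{k}}. \label{eq_window}
\end{equation}
Since $\log \sigma \leq \log t + \log(1 + \sigma/t)$, inequality (\ref{eq_key}) implies that $\EE L_{n+1-k} \leq \log t + C n (\log t) / (kt)$ for all $t \geq 4$.
Take $t = 4 (n/k) \log(3n/k)$, and repeat the argument for the reciprocals $1/\sigma_i$. With a suitable constant in the definition of $R_k$, we find that
\begin{equation}
-\log R_k \leq \EE L_1 \leq \EE L_{n+1-k} \leq \log R_k. \label{eq_means}
\end{equation}
The two tail bounds follow from (\ref{eq_window}) and (\ref{eq_means}), because $\log \sigma_{n+1-k} \leq L_{n+1-k}$ and $\log \sigma_k \geq L_1$.

\medskip Next, $D^2 \Phi(X) \leq \sigma_{n+1-k} A$ on a subspace of codimension $k-1$. This subspace meets the span of the first $i+k-1$ eigenvectors of $A$ in a subspace of dimension at least $i$.
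The min-max principle gives $\lambda_i \leq \sigma_{n+1-k} \, \alpha_{i+k-1}$, and in the same way $\lambda_i \geq \sigma_k \, \alpha_{i-k+1}$. Now (\ref{eq_interlace}) follows from the tail bounds with $r = 1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_rigid}]
The passage from a Poincar\'e inequality to rigidity at a rate close to $n^{-1/3}$ is in the spirit of Bobkov and G\"otze \cite{BG}.
We keep the notation of the previous proof. For $k \leq i \leq n+1-k$ we have $L_{i-k+1} \leq \log \sigma_i \leq L_i$, and therefore (\ref{eq_window}) gives
$$ \sqrt{Var[\log \sigma_i]} \leq \frac{4}{\sqrt{k}} + \EE L_i - \EE L_{i-k+1}. $$
The sequence $\EE L_j$ is non-decreasing. When we sum over $i$, each of its increments is counted at most $k$ times, so by (\ref{eq_means}) the differences add up to at most $2k \log R_k \leq C k \log(2n)$.
There are at most $2k$ remaining indices, and for each of them $Var[\log \sigma_i] \leq 4$ by Proposition \ref{prop_conc}. Altogether,
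$$ \frac{1}{n} \sum_{i=1}^n \sqrt{Var[\log \sigma_i]} \leq \frac{4}{\sqrt{k}} + \frac{C k \log(2n)}{n}. $$
We let $k$ be the integer part of $(n / \log(2n))^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
The identity (\ref{eq_logdet}) does not require $\nu$ to be log-concave or to have a density. Normalizing as in the proof of Theorem \ref{thm2} and using Theorem \ref{thm_main}(ii), we obtain
$\EE \sum_i \min \{ \sigma_i, t \} \leq C n t^{1/3} \log t$ for $t \geq 4$. The desired bound follows from (\ref{eq_power}), as $t^{p - 5/3} \log t$ is integrable at infinity when $p < 2/3$.

\medskip For the endpoint, let $\mu$ be uniform on $(0, e^{-3})$ and let $\nu$ be its image under $T(x) = -x^{-1/2} / \log(1/x)$. Then $T \in L^2(\mu)$ and $T'(x) \geq x^{-3/2} / (6 \log(1/x))$.
So $T$ is the Brenier map, and $(T')^{2/3}$ is not integrable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_example}]
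The example is a measure that lies close to a paraboloid, and it is akin to the suspension construction of \cite{BKL}. Let $N = n-1$, let $G$ be a standard Gaussian in $\RR^N$, and let $\mathcal E$ be an independent standard exponential variable.
Put $S = |G|^2/2 + \mathcal E$ and $m = \sqrt{N/2 + 1}$, so that $\EE S = Var[S] = m^2$. The density of $(G,S)$ is proportional to $e^{-s}$ on the convex set $\{ (x,s) \, ; \, s \geq |x|^2/2 \}$.
Hence the law $\mu$ of $(G, (S - m^2)/m)$ is log-concave, and it is isotropic. Let $v$ be the last coordinate vector of $\RR^n$.

\medskip Write $\mu'$ and $\nu'$ for the images of $\mu$ and of the standard Gaussian measure under $(x,s) \mapsto (|x|, s)$. These are log-concave measures in the plane.
Their Brenier potential $\phi$ is non-decreasing in the first variable. Thus $\Phi(x,s) = \phi(|x|, s)$ is convex on the support of $\mu$, and its gradient is the Brenier map in question.
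The plane spanned by $(x,0)$ and $v$ is invariant under $D^2 \Phi(x,s)$, which acts on it as $D^2 \phi$.

\medskip Consider the vector $w = (-\sqrt{N}/m, 1) \in \RR^2$, which satisfies $1 \leq |w|^2 \leq 3$. We have
$$ w \cdot \left( |G|, \frac{S}{m} \right) = \frac{1}{m} \left( \frac{(|G| - \sqrt{N})^2}{2} + \mathcal E - \frac{N}{2} \right), $$
and $\EE (|G| - \sqrt{N})^4 \leq C$. Therefore $\Sigma_{\mu'} w \cdot w \leq C/n$. On the other hand $\Sigma_{\nu'} \geq c \, \Id$.
The matrix $A$ associated with the pair $\mu', \nu'$ satisfies $\Sigma_{\mu'} = A^{-1} \Sigma_{\nu'} A^{-1}$, whence $|A^{-1} u|^2 \leq C/n$ for $u = w / |w|$.
By the Cauchy-Schwarz inequality, $(u \cdot z)^2 \leq (A^{-1} u \cdot u)(A z \cdot z)$ for all $z \in \RR^2$. That is, $A \geq c \sqrt{n} \, u \otimes u$.

\medskip Theorem \ref{thm2} in dimension two and Markov's inequality show that $D^2 \phi \geq c A \geq c \sqrt{n} \, u \otimes u$ with $\mu'$-probability at least $1/2$.
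The function $x \mapsto x^p$ is operator monotone for $0 < p < 1$, and the second coordinate of $u$ is at least $1/\sqrt{3}$. On this event we thus have $(D^2 \Phi)^p v \cdot v \geq c \, n^{p/2}$.
\end{proof}

Two questions remain open. The first is whether the logarithm in $R_k$ can be removed. This would follow from the bound $\EE \, \# \{ i \, ; \, \sigma_i > t \} \leq Cn/t$, whereas (\ref{eq_key}) gives only $C n (\log t)/t$.
Since (\ref{eq_key}) is itself sharp, a different functional would be needed. The second question concerns the weighted Riemannian manifold studied in \cite{KK}, whose metric is $D^2 \Phi$ and whose measure is $\mu$.
When $\mu$ and $\nu$ are isotropic, our results compare this metric with the Euclidean one in most directions. We do not know whether its spectral gap is bounded below by a universal constant.
The case $\mu = \nu$ is the Kannan-Lov\'asz-Simonovits conjecture, which is now a theorem (see \cite{BKL, milman}).

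\end{document}
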